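\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\algtext*{EndFor}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\congest}{{\sc Congest}}
\newcommand{\hops}{\mathrm{hops}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{All Pairs Shortest Paths in $O(n)$ Rounds in the {\sc Congest} Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that computes exact weighted all pairs shortest paths (APSP) in $O(n)$ rounds in the \congest{} model, with high probability and in expectation. It handles directed and undirected graphs with polynomially bounded integer weights. The bound matches the $\Omega(n)$ lower bound of Censor-Hillel, Khoury and Paz, so the randomized round complexity of the problem is $\Theta(n)$. The best earlier algorithms take $n\cdot\mathrm{polylog}\,n$ rounds.

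A linear bound allows a link to carry only $O(\log n)$ bits per source on average, which is the length of a constant number of distance values. Our main technique meets this budget by refining the distance estimates from all levels of a blocker set hierarchy together, from the most significant bit to the least. We show that a node pays for essentially disjoint ranges of bits at different levels.

The other main component computes the distances that the blocker sets miss. We show that every path that improves on the blocker estimates has few hops, whether or not it is a shortest path. The remaining distances can then be found with a constant number of messages per node and source.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the all pairs shortest paths (APSP) problem in the \congest{} model (Section~\ref{sec:model}), the processors of a network are the nodes of a weighted graph $G=(V,E)$ with $|V|=n$. Each node $v$ has to learn its exact distance $\delta(x,v)$ from every source $x\in V$.

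For unweighted graphs of hop diameter $D$ the round complexity is $\Theta(n/\log n+D)$~\cite{FHW12,HFQ16}. For weighted graphs, Censor-Hillel, Khoury and Paz~\cite{CKP17} proved a lower bound of $\Omega(n)$. They also showed that the usual reductions from two-party communication cannot give more (see also~\cite{ACKP19}). To our knowledge it has remained open whether the complexity is linear or super-linear.

\medskip\noindent{\bf Overview of our contributions.}
We show that it is linear. Table~\ref{tab:results} lists the earlier bounds. The closest are the randomized $\tilde O(n)$-round algorithms of Bernstein and Nanongkai~\cite{BN19} and of Ghaffari and Trygub~\cite{GT24}.

\begin{table}[h]
\centering\small
\caption{Round complexity of exact weighted APSP. ``Integer'' means polynomially bounded integer weights, and $\tilde O$ hides polylogarithmic factors.}\label{tab:results}
\begin{tabular}{|l|c|c|c|c|}
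\hline
Reference & Weights & Type & Graphs & Rounds\\ \hline
Elkin~\cite{Elk17} & Arbitrary & Randomized & Undirected & $\tilde O(n^{5/3})$\\
Huang et al.~\cite{HNS17} & Integer & Randomized & Both & $\tilde O(n^{5/4})$\\
Agarwal et al.~\cite{ARKP18} & Arbitrary & Deterministic & Both & $\tilde O(n^{3/2})$\\
Agarwal, Ramachandran~\cite{AR20} & Arbitrary & Deterministic & Both & $\tilde O(n^{4/3})$\\
Bernstein, Nanongkai~\cite{BN19} & Arbitrary & Randomized & Both & $\tilde O(n)$\\
Ghaffari, Trygub~\cite{GT24} & Integer & Randomized & Undirected & $\tilde O(n)$\\ \hline
{\bf This paper} & {\bf Integer} & {\bf Randomized} & {\bf Both} & $\boldsymbol{O(n)}$\\ \hline
Lower bound~\cite{CKP17} & Integer & Randomized & Both & $\Omega(n)$\\ \hline
\end{tabular}
\end{table}

Our starting point is the scheme of Ullman and Yannakakis~\cite{UY91}, in the form used by Agarwal and Ramachandran~\cite{AR20}. One finds a {\em blocker set} that meets the long shortest paths, delivers to each blocker node its distance from every source, and extends these distances by a few hops. For a linear bound, each of these tasks must be done with $O(\log n)$ bits per source and link. Each must also be done with the equivalent of $O(1)$ traversals of the network, since one traversal can take $n-1$ rounds. We achieve this with three components.

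\subparagraph*{(1) Relay nodes (Step 2).}
Delivering $\delta(x,c)$ from a source $x$ to a blocker node $c$ is the {\em reversed $q$-sink} problem of~\cite{HNS17,AR20}, and it is a bottleneck in both papers. We carry a distance value only as far as a {\em relay node} that lies early on the shortest path from $x$ to $c$. A small set of relay nodes, shared by all sources, makes this cheap.

\subparagraph*{(2) Joint refinement of all levels (Steps 3 and 4).}
Each node must then find its best relay node for each source. We use $\Theta(\log\log n)$ levels of blocker and relay nodes. A level with more relay nodes needs longer names for them, but its messages travel fewer hops, because they are stopped by the blocker nodes of the level before it. Treating the levels one after another would cost $\Theta(\log n)$ bits per level. Instead, every relay node announces its value with a penalty, and all the penalties shrink together. As they shrink, the best relay node for a given node moves through the levels in one direction, up to small overlaps. The cost of all levels together is then $O(\log n)$ bits (Lemma~\ref{lem:amortize}).

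\subparagraph*{(3) Extension with a constant number of messages (Step 5).}
Once the distances through a random blocker set are known, every path that does better has at most $n^{1-\Omega(1)}$ hops. This leaves time for approximate searches with relative error $n^{-\Omega(1)}$, and a constant number of such searches gives exact distances.

\begin{theorem}\label{thm:main}
There is a Las Vegas distributed algorithm that computes APSP in $O(n)$ rounds, with high probability and in expectation, on any $n$-node directed or undirected graph that has integer edge weights of absolute value $n^{O(1)}$ and no negative cycle.
\end{theorem}

The theorem is optimal by~\cite{CKP17}. For instance, a leaf of a star with weights in $\{1,\dots,n\}$ has to receive $\Omega(n\log n)$ bits over one link. The theorem also gives shortest path routing tables, all eccentricities, and the weighted diameter and radius in $O(n)$ rounds. Our algorithm is randomized and uses the bound on the weights, so it does not answer the question in~\cite{AR20} about deterministic algorithms.

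\begin{algorithm}[t]
\caption{Overall APSP Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State Normalize the weights (Section~\ref{sec:overall}).
\State Construct blocker sets $Q_j$ and relay sets $R_j$ for the levels $j=1,\dots,J$ (Section~\ref{sec:relay}).
\State Compute the distances $D_{J_0}(x,v)$ through the relay nodes of the levels $1,\dots,J_0$ (Section~\ref{sec:small}).
\State Compute the distances $D_J(x,v)$ through the relay nodes of all levels (Section~\ref{sec:large}).
\State Compute $\delta(x,v)$ from $D_J(x,v)$ by $h$-hop extension (Section~\ref{sec:extension}).
\State Check the result, and return to Step 2 if the check fails.
\end{algorithmic}
\end{algorithm}

\medskip\noindent{\bf Earlier techniques that we use.}
A hierarchy of sampled nodes, and the rule that a node forwards only messages that improve its estimate, come from~\cite{BN19}. Our relay nodes play a role similar to that of the bottleneck nodes in~\cite{HNS17,AR20}. Revealing numbers a few bits at a time is the idea behind scaling~\cite{Gab85}. Section~\ref{sec:small} uses the random order argument of least-element lists~\cite{Coh97}. Section~\ref{sec:large} combines the random shifts of Miller, Peng and Xu~\cite{MPX13} with buckets as in $\Delta$-stepping~\cite{MS03}. Lemma~\ref{lem:wave} is the rounding method of~\cite{KS97,Nan14}. Lemma~\ref{lem:reduce} is the smoothing reduction of Rozho\v{n} et al.~\cite{RHMGZ23}, which we reprove with parameters that make the number of calls constant. Protocols are run together by random delays~\cite{LMR94,Gha15}, which we analyze at the level of single bits. The joint refinement and its amortized analysis are, as far as we know, new.

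\subparagraph*{Roadmap.}
Section~\ref{sec:overall} describes the overall algorithm and derives Theorem~\ref{thm:main}. Sections~\ref{sec:relay}, \ref{sec:refine} and~\ref{sec:extension} present the three components. The Appendix has the broadcast, scheduling and multi-source primitives.

\subsection{Congest Model}\label{sec:model}

The network is the undirected graph underlying $G$, and it is connected. Each node has a unique $O(\log n)$-bit ID and unbounded local computation. It initially knows only its incident edges and their weights. In each synchronous round a node can send one {\em word} of $O(\log n)$ bits over each link, in either direction. In our algorithm a node always sends the same message to all its neighbors. At the end, each node $v$ must know $\delta(x,v)$ and the last edge of a shortest path from $x$ to $v$, for every source $x$.

Logarithms are to base 2. An event holds with high probability (w.h.p.) if it fails with probability $n^{-C}$ for as large a constant $C$ as we wish. Hidden constants depend on $C$ and on the exponent in the weight bound, and we make no attempt to keep them small. We assume that $n$ exceeds a suitable constant.

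\section{Overall APSP Algorithm}\label{sec:overall}

Step 1 of Algorithm~\ref{alg:main} takes $O(n)$ rounds. The nodes elect a leader, build a BFS tree, and learn $n$, all IDs and the largest absolute weight. An undirected edge is treated as two directed edges. Negative weights are removed by Johnson's reweighting~\cite{Joh77}, using one run of Bellman--Ford and a broadcast of the $n$ potentials. If a link has an edge in only one direction, we add the reverse edge with a weight larger than that of any simple path. Finally we replace each weight $w$ by $nw+1$. The original distances and shortest paths can be recovered locally from the new ones.

From now on, $G$ is strongly connected and its weights are positive integers. All shortest paths from $u$ to $v$ have the same number of edges, namely $\hops(u,v)=\delta(u,v)\bmod n$. We fix a power of two $U=n^{O(1)}$ that exceeds all distances. In the shortest path tree $T_u$, the parent of $v\ne u$ is the in-neighbor $y$ of least ID with $\delta(u,y)+w(y,v)=\delta(u,v)$.

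The parameters of level $j\ge1$ are
\[
\ell_j=2^{j+3},\qquad N_j=2^{\ell_j},\qquad r_1=n,\qquad r_j=2\lceil n/N_j^{1/4}\rceil\quad(j\ge2).
\]
Thus $N_{j+1}=N_j^2$. Let $J$ be the last level with $N_J\le n^{1/20}$, so that $N_J>n^{1/40}$ and $\sum_{j\le J}\ell_j=O(\log n)$. Let $J_0<J$ be the last level with $\ell_j<100\log\log n$. Let $h=\lceil Cn\ln n/N_J\rceil$ for a large constant $C$.

\begin{definition}[{\bf Relay System}]\label{def:relay}
A {\em relay system} consists of blocker sets $Q_j\subseteq V$ and relay sets $R_j\subseteq V$ for $1\le j\le J$, known to all nodes, with the following properties.
\begin{description}
\item[(R1)] $|R_j|\le 2N_j^3$. For every $u\in R_j$, each node knows the distance from $u$ to itself and to each of its neighbors.
\item[(R2)] Each source $x$ has a set $R_j(x)\subseteq R_j$ of at most $N_j$ nodes. Each $u\in R_j(x)$ knows that it is in this set and knows $\delta(x,u)$. For every $c\in Q_j$, some $u\in R_j(x)$ has $\delta(x,u)+\delta(u,c)=\delta(x,c)$.
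\item[(R3)] For $j\ge2$ and $u\in R_j$, every path in $T_u$ that starts at $u$ and has $r_j$ edges meets $Q_{j-1}$.
\item[(R4)] For all $x$ and $v$, fewer than $h$ nodes $y$ satisfy
$\delta(x,y)+\delta(y,v)<\min_{c\in Q_J}\{\delta(x,c)+\delta(c,v)\}$.
\end{description}
\end{definition}

Step 2 constructs a relay system. Steps 3 and 4 compute, at each node $v$ and for each source $x$, the values $D_{J_0}(x,v)$ and $D_J(x,v)$. These are defined by $D_0(x,v)=U$ and
\[
D_j(x,v)=\min\Big\{D_{j-1}(x,v),\ \min_{u\in R_j(x)}\{\delta(x,u)+\delta(u,v)\}\Big\}.
\]
By (R2) and the triangle inequality,
\begin{equation}\label{eq:D}
\delta(x,v)\ \le\ D_j(x,v)\ \le\ \delta(x,c)+\delta(c,v)\qquad\text{for all }c\in Q_j .
\end{equation}
Step 5 turns the upper bounds $D_J$ into exact distances.

\begin{theorem*}{\bf \ref{thm:main}} (restated)
Algorithm~\ref{alg:main} computes APSP, and it takes $O(n)$ rounds w.h.p.\ and in expectation.
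\end{theorem*}

\begin{proof}
By Lemmas~\ref{lem:relay}, \ref{lem:small}, \ref{lem:large} and~\ref{lem:extension}, each of Steps 2--5 succeeds w.h.p.\ within $O(n)$ rounds. We run these steps on a fixed timetable and drop any messages that do not fit.

In Step 6 each node sends its $n$ computed values $\hat\delta(x,v)$ to its neighbors. It checks that $\hat\delta(v,v)=0$ and that $\hat\delta(x,v)=\min_{(y,v)\in E}\{\hat\delta(x,y)+w(y,v)\}$ for $x\ne v$, and it broadcasts the verdict. Since the weights are positive, the true distances are the only solution to these equations. An edge that attains the minimum is the last edge of a shortest path. So the output is always correct, each attempt takes $O(n)$ rounds, and each attempt succeeds w.h.p.
\end{proof}

\section{Computing Blocker Sets and Relay Nodes}\label{sec:relay}

Algorithm~\ref{alg:relay} constructs the relay system. The first levels are too small for sampling to succeed w.h.p., so we run several trials in parallel and keep one that works.

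\begin{algorithm}[h]
\caption{Constructing a Relay System}\label{alg:relay}
\begin{algorithmic}[1]
\Statex Lines 1--5 are run for $\Theta(\log n)$ independent trials and all $j\le J$ in parallel.
\State The leader draws $N_j$ nodes uniformly and independently, and broadcasts this set $Q_j$.
\State For each $c\in Q_j$, compute all distances $\delta(v,c)$ and a shortest path in-tree $I_c$, breaking ties by ID.
\State Process $I_c$ from the leaves up. Let $\mathit{count}(v)$ be 1 plus the sum of $\mathit{count}$ over the unmarked children of $v$. Mark $v$ in $I_c$ if $\mathit{count}(v)\ge n/N_j^2$ or $v=c$.
\State Broadcast the set $R_j$ of nodes marked in some $I_c$ with $c\in Q_j$. For each $u\in R_j$, compute all distances $\delta(u,v)$ and send them to the neighbors.
\State Test (R3) by a pass down each tree $T_u$.
\State Keep the first trial that passes the test.
\State {\bf For each $j$ and $c\in Q_j$ in sequence:} every node $x$ sends $(x,\delta(x,c))$ up $I_c$ to the first marked node $u$, possibly $x$ itself. Node $u$ joins $R_j(x)$ and sets $\delta(x,u)=\delta(x,c)-\delta(u,c)$.
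\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:relay}
W.h.p., Algorithm~\ref{alg:relay} constructs a relay system in $O(n)$ rounds.
\end{lemma}

\begin{proof}
The counts of different marked nodes of $I_c$ refer to disjoint sets of nodes. So $I_c$ has at most $N_j^2+1$ marked nodes, and (R1) holds. In Line 7, each source $x$ acquires one relay node for each $c\in Q_j$, and this node lies on a shortest path from $x$ to $c$. This gives (R2).

For (R3), fix a trial, a level $j\ge2$ and a node $u\in R_j$, and let $a=r_j/2$. At most $n/a\le N_j^{1/4}$ nodes of depth $a$ in $T_u$ have a descendant of depth $2a$. It suffices that $Q_{j-1}$ meets the paths from $u$ to these nodes. The set $Q_{j-1}$ consists of $N_j^{1/2}$ samples that are independent of $R_j$. So it misses one given path with probability at most $\exp(-N_j^{1/2}a/n)\le\exp(-N_j^{1/4})$. Since $N_2=2^{32}$, a trial fails with probability at most
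\[
\sum_{j\ge2}2N_j^{13/4}\exp(-N_j^{1/4})<1/2 .
\]
Hence some trial passes w.h.p.

For (R4), sort the nodes $y$ by $\delta(x,y)+\delta(y,v)$. The set $Q_J$ misses the first $h$ of them with probability at most $(1-h/n)^{N_J}\le n^{-C}$. We take a union bound over $x$, $v$ and the trials.

It remains to count rounds. All trials together involve $O(N_J^3\log n)\le n^{1/3}$ trees. So Lines 2 and 4 take $O(n)$ rounds by Lemma~\ref{lem:multi}, which Line 2 applies to the reversed graph. Each node then knows its depth and parent in every tree, and tells them to its neighbors. In Lines 3 and 5, the pass over one tree takes $n$ rounds and one message per node, so all passes take $O(n)$ rounds by Corollary~\ref{cor:schedule}(b).

In Line 7, the messages that pass through an unmarked node $v$ come from a subtree with $\mathit{count}(v)<n/N_j^2$ nodes. Pipelined upcast therefore takes $O(n/N_j^2)$ rounds per tree, and $\sum_jO(n/N_j)=O(n)$ rounds in all.
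\end{proof}

\section{An $O(n)$ Rounds Algorithm for Steps 3 and 4 of Algorithm~\ref{alg:main}}\label{sec:refine}

Both steps solve the same problem for a range of levels $j_1,\dots,j_2$: given $D_{j_1-1}$, compute $D_{j_2}$. We fix the relay system and describe the protocol for one source $x$, measuring its time in {\em logical rounds}. The $n$ protocols are then run together by Lemma~\ref{lem:schedule}. Section~\ref{sec:joint} gives the part that the two steps share. Sections~\ref{sec:small} and~\ref{sec:large} say what is sent in each case.

\subsection{Joint Refinement}\label{sec:joint}

An {\em emitter} of level $j$ is a node $u\in R_j(x)$, and its {\em value} is $f(u)=\delta(x,u)$. A node that lies in several of these sets counts as a separate emitter for each.

The emitters of the levels $j_1,\dots,j_2$ are split into {\em groups} $1,\dots,\Gamma$, some of which may be empty. Each group lies within one level, and groups of earlier levels come first. Group $g$ has an integer {\em block length} $b_g\ge1$ and a {\em lag} $k_g$, where
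\[
k_1=0,\qquad k_{g+1}=k_g+2b_g+1 .
\]
The number of groups in each level and their block lengths will not depend on $x$. In both cases we will have $\sum_gb_g=O(\log n)$. So the clock $\tau$ in Algorithm~\ref{alg:joint} takes $O(\log n)$ values.

\begin{algorithm}[h]
\caption{Joint Refinement for Source $x$}\label{alg:joint}
\begin{algorithmic}[1]
\State {\bf At each node $v$:} $F(v)\gets D_{j_1-1}(x,v)$.
\For{$\tau=\log U$ down to $-k_{\Gamma+1}$}
\For{each group $g$ such that $b_g$ divides $\tau$} \Comment{an {\em update} of $g$, with exponent $e=\tau+k_g$}
\State Each emitter $u$ in $g$ picks a new {\em offer} $W(u)$, an integer multiple of $2^e$ that satisfies (\ref{eq:offer}).
\State {\bf At each node $v$:} $F(v)\gets\min\{F(v),\ \min_{u\in g}\{W(u)+\delta(u,v)\}\}$.
\EndFor
\EndFor
\State {\bf At each node $v$:} output $\lfloor F(v)\rfloor$.
\end{algorithmic}
\end{algorithm}

An offer of group $g$ with exponent $e$, which may be negative, must satisfy
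\begin{equation}\label{eq:offer}
f(u)+2^e\ \le\ W(u)\ <\ f(u)+2^{e+b_g}.
\end{equation}
For the analysis, each emitter starts with such an offer for the least multiple $\tau$ of $b_g$ that exceeds $\log U$. These initial offers are larger than $U$. The exponent drops by $b_g$ between updates, so by (\ref{eq:offer}) offers only decrease. Hence, between updates,
\begin{equation}\label{eq:F}
F(v)=\min\Big\{D_{j_1-1}(x,v),\ \min_u\{W(u)+\delta(u,v)\}\Big\},
\end{equation}
where $u$ ranges over all emitters. In particular, $F(v)\le F(y)+w(y,v)$ for every edge $(y,v)$.

When the clock shows $\tau$, the current offers of group $g$ have exponent at most $\tau+b_g+k_g$. So
\begin{equation}\label{eq:penalty}
f(u)\ <\ W(u)\ <\ f(u)+2^{\tau+k_{g+1}-1}\qquad\text{for all }u\in g .
\end{equation}
At the end, every offer is within $1/2$ of its value, and so the output is $D_{j_2}(x,v)$.

Each node also keeps track of $F$ at its neighbors. The initial values are exchanged in $O(n)$ rounds for all sources, and later values will be deduced from the messages. While we discuss an update, $F$ means the values just before it. We say that $u$ {\em improves} $v$ in the update if its new offer satisfies $W(u)+\delta(u,v)<F(v)$.

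\begin{lemma}\label{lem:short}
(a) If $y$ is the parent of $v$ in $T_u$, then $\delta(u,y)-F(y)\le\delta(u,v)-F(v)$.

(b) If an emitter $u$ of level $j$ improves $v$, then $\hops(u,v)<r_j$.
\end{lemma}

\begin{proof}
Part (a) follows from $F(v)\le F(y)+w(y,v)$. It implies that if $u$ improves $v$, then $u$ improves every ancestor of $v$ in $T_u$.

Part (b) is trivial for $j=1$. For $j\ge2$, by (R3) it suffices to show that $u$ improves no node $c\in Q_{j-1}$. Let $u$ be in group $g$. If $j=j_1$, then $F(c)\le D_{j-1}(x,c)=\delta(x,c)$ by (\ref{eq:D}). If $j>j_1$, then by (R2) an emitter $u'$ of an earlier group has $f(u')+\delta(u',c)=\delta(x,c)$. In that case (\ref{eq:F}) and (\ref{eq:penalty}) give $F(c)<\delta(x,c)+2^{\tau+k_g-1}$. In both cases
\[
F(c)<f(u)+\delta(u,c)+2^{\tau+k_g}\le W(u)+\delta(u,c).\qedhere
\]
\end{proof}

We now bound how often a node can be improved. Fix $v$ and let
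$\rho_g=\min_{u\in g}\{f(u)+\delta(u,v)\}$, with $\rho_g=\infty$ for an empty group. The update of a nonempty group $g$ at time $\tau$ is {\em live} at $v$ if
\begin{equation}\label{eq:live}
\rho_g<\rho_i-2^{\tau+k_g-1}\ \text{ for all }i<g,
\qquad
\rho_g<\rho_i+2^{\tau+k_{i+1}-1}\ \text{ for all }i>g .
\end{equation}
This condition depends on the groups but not on the offers.

\begin{lemma}\label{lem:amortize}
(a) If $u\in g$ improves $v$ in an update, then the update is live at $v$, and $f(u)+\delta(u,v)<\rho_i$ for all $i<g$.

(b) The sum of the block lengths over all updates that are live at $v$ is $O(\log n)$.
\end{lemma}

\begin{proof}
(a) By (\ref{eq:offer}), (\ref{eq:F}) and (\ref{eq:penalty}), every $i\ne g$ satisfies
\[
f(u)+\delta(u,v)+2^{\tau+k_g}\ <\ F(v)\ <\ \rho_i+2^{\tau+k_{i+1}-1}.
\]
For $i<g$ we have $k_{i+1}\le k_g$, so $f(u)+\delta(u,v)<\rho_i-2^{\tau+k_g-1}$. Both claims follow, since $\rho_g\le f(u)+\delta(u,v)$.

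(b) Consider only groups that have a live update. Let $\tau_g^-$ and $\tau_g^+$ be the least and the greatest time of a live update of $g$. Let $i<g$. We apply (\ref{eq:live}) to $g$ at time $\tau_g^+$ and to $i$ at time $\tau_i^-$, and get
\[
2^{\tau_g^++k_g-1}\ <\ \rho_i-\rho_g\ <\ 2^{\tau_i^-+k_{g+1}-1}.
\]
Therefore $\tau_g^+-2b_g\le\tau_i^-$. This shows that the intervals $A_g=[\tau_g^-,\tau_g^+-2b_g)$, some of which may be empty, are pairwise disjoint. They lie in the range of the clock, so their total length is $O(\log n)$.

The updates of $g$ are $b_g$ apart. So its live updates contribute at most $\tau_g^+-\tau_g^-+b_g\le|A_g|+3b_g$ to the sum. Adding over $g$ gives $O(\log n)$.
\end{proof}

It remains to carry out an update so that a node sends about $b_g$ bits if the update is live at it, and nothing otherwise.

\subsection{Case (i): Levels $j\le J_0$}\label{sec:small}

At these levels $|R_j|\le\mathrm{polylog}\,n$, so relay nodes have $O(\log\log n)$-bit names. The difficulty is that a message may travel $\Omega(n)$ hops. We can therefore afford only a few updates, and only constant delay per hop. We use long blocks and send them one bit at a time.

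\subparagraph*{Groups and offers.}
For level $j$, cut $[0,1]$ into the interval $[0,N_j^{-2}]$ followed by intervals of the form $(a,\,a(1+\ell_j^{-2})]$, with the last one truncated at 1. There are $O(\ell_j^3)$ intervals, and each defines a group, in increasing order. Each emitter $u$ draws an independent uniform $\theta(u)\in[0,1]$ and joins the group whose interval contains it.

These groups have block length $b=\lceil(\log n)/\ell_j^4\rceil$, so each has $O(\ell_j^4)$ updates. As required,
\[
\sum_gb_g=\sum_{j\le J_0}O\big((\log n)/\ell_j+\ell_j^3\big)=O(\log n).
\]
The offer with exponent $e$ is $W_e(u)=2^e(\lceil f(u)/2^e\rceil+1)$. It satisfies (\ref{eq:offer}), and
\begin{equation}\label{eq:digit}
W_{e+1}(u)-W_e(u)\in\{2^e,\ 2\cdot2^e\}.
\end{equation}

\subparagraph*{An update.}
At the start of Step 3, the leader draws an independent uniform offset $o_u\in\{0,\dots,r_j-1\}$ for each $j\le J_0$ and $u\in R_j$, and broadcasts it. The same offsets serve all sources.

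An update with exponent $e$ lasts $3r_j$ logical rounds. For an emitter $u$ of the group, let $W^p=W_{e+b-p}(u)$ for $0\le p\le b$. This sequence decreases from the old offer to the new one. Node $v$ {\em joins the stream} of $u$ at the least $p$ with $W^p+\delta(u,v)<F(v)$, if there is one. By (\ref{eq:F}), this $p$ is at least 1. Node $v$ then sends the following.
\begin{itemize}
\item In round $o_u+\hops(u,v)+p$ of the update, a {\em header}. It names the update, $u$ and $p$, and it gives the parity of $W^p/2^{e+b-p}$.
\item In round $o_u+\hops(u,v)+p'$, for each $p'=p+1,\dots,b$, one bit. By (\ref{eq:digit}), this bit determines $W^{p'}$ from $W^{p'-1}$.
\end{itemize}

The header determines $W^p$ for every neighbor of $v$. Indeed, by (\ref{eq:digit}) and the minimality of $p$, the number $W^p$ is one of the two largest multiples of $2^{e+b-p}$ that are less than $F(v)-\delta(u,v)$. The neighbors know both $F(v)$ and $\delta(u,v)$.

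If $v\ne u$ has to join at $p$, then by Lemma~\ref{lem:short}(a) its parent in $T_u$ joins at or before $p$. So $v$ learns each $W^{p'}$ with $p'\ge p$ one round before it has to pass it on. Thus $v$ joins exactly the streams of the emitters that improve it. By Lemma~\ref{lem:short}(b), these streams end within the $3r_j$ rounds. Afterwards $v$ and its neighbors know the new value of $F(v)$.

\begin{lemma}\label{lem:streambits}
For each source and each node $v$, the expected total length of the streams that $v$ sends is $O(\log n)$ logical rounds. The expected number of headers is $(\log\log n)^{O(1)}$.
\end{lemma}

\begin{proof}
Sort the emitters of level $j$ as $u_1,u_2,\dots$ by nondecreasing $f(u)+\delta(u,v)$. For $i\ge2$ let $\mu_i=\min_{i'<i}\theta(u_{i'})$. Call $u_i$ a {\em repeat} if $\theta(u_i)$ lies in the same interval as $\mu_i$. That interval has length at most $N_j^{-2}+\mu_i/\ell_j^2$, and $\Ex[\mu_i]=1/i$. So the expected number of repeats is at most
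\[
\sum_{i=2}^{N_j}\Big(N_j^{-2}+\frac1{i\,\ell_j^2}\Big)=O(1/\ell_j).
\]

Suppose that $u_i$ improves $v$ in some update, and that an emitter before it in the sorted order does too. Then one of $u_1,\dots,u_{i-1}$ is in the group of $u_i$. By Lemma~\ref{lem:amortize}(a), none of them is in an earlier group. So $u_i$ is a repeat.

Hence, apart from the streams of repeats, $v$ joins at most one stream per update, and only in live updates. These streams have total length $O(\log n)$ by Lemma~\ref{lem:amortize}(b). The streams of one repeat have total length $O(\log n)$ over all updates, and the expected number of repeats in all levels is $\sum_jO(1/\ell_j)=O(1)$. The bound on headers follows in the same way, because there are only $(\log\log n)^{O(1)}$ updates.
\end{proof}

\begin{lemma}\label{lem:small}
W.h.p., Step 3 computes $D_{J_0}$ in $O(n)$ rounds.
\end{lemma}

\begin{proof}
The protocol for one source lasts $\sum_{j\le J_0}O(\ell_j^7r_j)=O(n)$ logical rounds.

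We first show that a node sends $O(1)$ streams of one source at a time. Fix $j$, $v$ and a round $t$ of an update. The stream of $u$ can be active at $v$ in that round only if $1\le t-o_u-\hops(u,v)\le b$. For different $u\in R_j$ these events are independent, and their probabilities add up to at most $|R_j|\,b/r_j\le(\mathrm{polylog}\,n)/n$. So w.h.p.\ only $O(1)$ of them occur, for all $j$, $v$ and $t$. Fix offsets with this property. The protocols for different sources are then independent.

We apply Lemma~\ref{lem:schedule} with $L=1$. A header determines the logical round in which it is sent. So by that lemma, $O(\log\log n)$ further bits identify its source, and a header has $O(\log\log n)$ bits in all. The later bits of a stream need no label. The neighbors of $v$ know from the headers which of its streams are running, so in each slot $v$ lists its new headers and then one bit for each running stream, in a fixed order.

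Let $X(t)$ be the number of bits that $v$ sends in logical round $t$ for one source. Then $X(t)=O(\log\log n)$, and $X(t)=O(1)$ if there is no header. Choose the constant $C$ so that $2^{X(t)/C}\le\sqrt{\log n}$ always holds. By Lemma~\ref{lem:streambits},
\[
\sum_t\Ex\big[2^{X(t)/C}-1\big]\ \le\ O(\log n)+(\log\log n)^{O(1)}\sqrt{\log n}\ =\ O(\log n).
\]
Summing over the $n$ sources gives the hypothesis of Lemma~\ref{lem:schedule}.
\end{proof}

\subsection{Case (ii): Levels $j>J_0$}\label{sec:large}

At these levels a name costs $\Theta(\ell_j)$ bits. So a node can afford to hear of only $O(1)$ emitters for every $\ell_j$ bits of progress. In return, messages travel fewer than $r_j$ hops, which leaves time to release the offers in nearly sorted order.

\subparagraph*{Groups and offers.}
Each level $j$ is a single group, with block length $b=\ell_j/16\ge6\log\log n$. These lengths add up to $O(\log n)$. In each update, each emitter $u$ draws a fresh geometric variable $Y_u$ with $\Pr[Y_u\ge i]=2^{-i}$ for $i\ge0$. It offers
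\[
W(u)=2^e\big(\lceil f(u)/2^e\rceil+2^b-1-\min\{Y_u,\,2^b-2\}\big),
\]
which satisfies (\ref{eq:offer}).

\subparagraph*{An update.}
The {\em gap} of $u$ at $v$ is $W(u)+\delta(u,v)-F(v)$. It is negative exactly when $u$ improves $v$. The old offer was less than $f(u)+2^{e+2b}$, so by (\ref{eq:F}) every gap exceeds $-2^{e+2b}$. Cut $[-2^{e+2b},0)$ into $2^{2b}$ half-open {\em buckets} of length $2^e$, numbered in increasing order.

The update has one {\em frame} for each bucket, and a frame has logical rounds $0,\dots,r_j-1$. In round $\hops(u,v)$ of frame $t$, node $v$ {\em announces} $u$ if the following three conditions hold:
\begin{itemize}
\item $v$ knows $W(u)$;
\item the gap of $u$ at $v$ lies in bucket $t$;
\item $v$ announced nothing in an earlier frame of this update.
\end{itemize}
The announcement names the update, $u$ and $t$. It confines $W(u)$ to a half-open interval of length $2^e$ that the neighbors of $v$ can compute. Since $W(u)$ is a multiple of $2^e$, they learn $W(u)$.

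\begin{lemma}\label{lem:bucket}
If $u$ has the least gap at $v$ in its group and this gap is negative, then $v$ announces $u$. All emitters that $v$ announces in the update have their gaps in the same bucket as $u$.
\end{lemma}

\begin{proof}
We use induction on $\hops(u,v)$, which is less than $r_j$ by Lemma~\ref{lem:short}(b). Let the gap of $u$ at $v$ lie in bucket $t$. No gap at $v$ lies in an earlier bucket, so $v$ is silent before frame $t$. If $v=u$, it knows $W(u)$.

Otherwise let $y$ be the parent of $v$ in $T_u$. Then $u$ also has the least gap at $y$, since an emitter that is better at $y$ would be better at $v$. By Lemma~\ref{lem:short}(a), its gap at $y$ is at most its gap at $v$. By induction, $y$ announces $u$ in round $\hops(u,v)-1$ of frame $t$ or of an earlier frame.

In both cases $v$ knows $W(u)$ in time. It announces $u$ in frame $t$, and it is silent in later frames.
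\end{proof}

So after the update, $v$ and its neighbors know the new value of $F(v)$. The next lemma is a discrete form of the argument in~\cite{MPX13}.

\begin{lemma}\label{lem:shift}
In one update, the number of announcements by $v$ is $O(1)$ in expectation and $O(\log n)$ w.h.p. It is zero if the update is not live at $v$.
\end{lemma}

\begin{proof}
The last claim follows from Lemma~\ref{lem:amortize}(a). Since $2^b\ge\log^6n$, the probability that some $Y_u$ exceeds $2^b-2$ is $n^{-\omega(1)}$. There are at most $n$ emitters, so we may analyze the offers without this cap.

Let $Z_u=Y_u-\lceil f(u)/2^e\rceil-\delta(u,v)/2^e$. By Lemma~\ref{lem:bucket}, every announced emitter has $Z_u>\max_{u'}Z_{u'}-1$. We show that more than $i$ emitters have this property with probability at most $2^{-i}$.

Rank the emitters by decreasing $Z_u$, breaking ties by ID. Condition on the set of the first $i$ emitters and on the variables of all the others. Let $z$ be the value of the emitter of rank $i+1$. The first $i$ variables remain independent. Each is conditioned on an event of the form $Y_u\ge y_u$, with $y_u\ge0$, which implies $Z_u\ge z$. Each of them therefore has $Y_u\ge y_u+1$, and hence $Z_u\ge z+1$, with probability $1/2$. For the emitter of rank $i+1$ to have the property, this must fail for all $i$ of them.
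\end{proof}

\begin{lemma}\label{lem:large}
W.h.p., Step 4 computes $D_J$ in $O(n)$ rounds.
\end{lemma}

\begin{proof}
Level $j$ has $O(\log n)$ updates, and each lasts $2^{2b}r_j=O(n/N_j^{1/8})$ logical rounds. Since $N_j\ge\log^{100}n$, the protocol for one source lasts $O(n/\log^2n)$ logical rounds. We apply Lemma~\ref{lem:schedule} with $L=\lceil\log^2n\rceil$.

An announcement determines its logical round. Together with the bits that identify its source, it has $O(\ell_j+\log\log n)=O(b)$ bits. By Lemmas~\ref{lem:amortize}(b) and~\ref{lem:shift}, a node sends $O(\log n)$ bits per source in expectation.

By Lemma~\ref{lem:shift} again, w.h.p.\ the number $X(t)$ of bits that a node sends for one source in one logical round never exceeds $CL$, for a constant $C$. Replace $X(t)$ by $\min\{X(t),CL\}$. Since $2^z-1\le z$ for $0\le z\le1$, the sum in Lemma~\ref{lem:schedule} is $O(n\log n/L)$.
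\end{proof}

\section{The $h$-hop Shortest Path Extension Algorithm}\label{sec:extension}

Extending the estimates by $h$ rounds of Bellman--Ford, as in~\cite{AR20}, would cost up to $h$ messages per node and source. We use a constant number of approximate searches instead. Let $K=\lceil n^{1/200}\rceil$ and $\kappa=6K^2$.

A {\em relaxation instance} of range $M\ge1$ has a label $\lambda(v)\in\{0,\dots,M\}$ at each node, and integer costs $\omega\ge0$ on a subset of the edges. The endpoints of an edge know its cost. Let $\lambda^*(v)$ be the minimum of $\lambda(y)+\omega(P)$ over all nodes $y$ and all paths $P$ from $y$ to $v$ in this subset, including the path with no edges. A {\em solution} gives each node $v$ an integer between $\lambda^*(v)$ and $\lambda^*(v)+M/\kappa$.

\begin{lemma}\label{lem:wave}
Consider a relaxation instance in which labels may also be $\infty$, and let $H,\kappa'\ge1$ be integers. There is a protocol with $O(H\kappa')$ rounds, in which each node sends at most one message, that computes values $\hat\lambda(v)\in\mathbb Z\cup\{\infty\}$ with $\hat\lambda(v)\ge\lambda^*(v)$. These values satisfy
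\[
\hat\lambda(v)\le\lambda(y)+\omega(P)+M/\kappa'
\]
for every path $P$ from $y$ to $v$ that has fewer than $H$ edges and $\lambda(y)+\omega(P)\le M$.
\end{lemma}

\begin{proof}
Let $\eta=M/(H\kappa')$, and replace each finite label and each cost $a$ by $\lfloor a/\eta\rfloor+1$. Run breadth-first search for $H\kappa'+H$ rounds, using the new numbers as delays. That is, $v$ fires in the first round $t$ that equals its own label, or equals the firing round of an in-neighbor plus the cost of the edge from it. It then informs its neighbors and outputs $\lfloor\eta t\rfloor$. A node that does not fire outputs $\infty$.

The rounding never decreases a value, and $\lambda^*(v)$ is an integer or $\infty$, so $\hat\lambda(v)\ge\lambda^*(v)$. On a path as in the statement, the rounding adds at most $H\eta=M/\kappa'$, and the search reaches $v$ in time.
\end{proof}

The next lemma follows the reduction in~\cite{RHMGZ23}. Its last sentence is what lets us use (R4).

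\begin{lemma}\label{lem:reduce}
Let $x$ be a source, and suppose that each node $v$ knows an integer $B(v)$ with $\delta(x,v)\le B(v)\le U$. Then all distances $\delta(x,v)$ can be computed by solving $O(1)$ relaxation instances one after another, with each node sending $O(1)$ further words. The ranges of the instances are $n^{O(1)}$ and do not depend on $x$. In each instance, if $\lambda^*(v)<\lambda(v)$, then every node $z$ on an optimal path to $v$ satisfies $\delta(x,z)+\delta(z,v)<B(v)$.
\end{lemma}

\begin{proof}
We maintain an integer potential $\psi\ge0$, initially zero. It satisfies $\psi(x)=0$, and the reduced weights $w'(y,v)=w(y,v)+\psi(y)-\psi(v)$ are nonnegative. The distance from $x$ under $w'$ is $d'(v)=\delta(x,v)-\psi(v)\ge0$. Each {\em phase} will shrink $d'$ by a factor of $\Omega(K)$. Fix a constant integer $s$ with $K^s\ge KU$.

A phase starts with the labels $\lambda(x)=0$ and $\lambda(v)=K(B(v)-\psi(v))$ for $v\ne x$. During the phase, labels are integers that only decrease, and they always satisfy $\lambda\ge Kd'$. Call $\lambda$ {\em $(\alpha,\Delta)$-smooth} if
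\[
\lambda(v)\le\lambda(y)+\alpha\,w'(P)+\Delta\qquad\text{for every path $P$ from any $y$ to any $v$.}
\]
The initial labels are $(K,K^s)$-smooth.

\medskip\noindent{\em One pass.}
Suppose that $\lambda$ is $(\alpha,\Delta)$-smooth, where $\alpha$ and $\Delta\ge1$ are integers and $K\le\alpha<2K$. We make it $(\alpha+1,\Delta/K)$-smooth. Let $\omega=(\alpha+1)w'$, and let $\bar\lambda(v)$ be the minimum of $\lambda(y)+\omega(P)$ over all paths $P$ in $G$ from any $y$ to $v$. Then $\bar\lambda\ge Kd'$, and $\bar\lambda$ is $(\alpha+1,0)$-smooth.

Let $P$, from $y$ to $v$, attain $\bar\lambda(v)$. We have
\[
\lambda(y)+(\alpha+1)w'(P)\le\lambda(v)\le\lambda(y)+\alpha w'(P)+\Delta ,
\]
so $w'(P)\le\Delta$. By smoothness, every node $z$ on $P$ has $\lambda(z)\le\lambda(y)+2K\Delta$. By the optimality of $P$, it also has $\lambda(z)\ge\lambda(y)$.

Let $M=6K\Delta$. Partition the integers into windows of length $M$ in two ways, with boundaries congruent to $0$ and to $M/2$ modulo $M$. In at least one of the two partitions, all labels on $P$ fall in the same window.

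Each partition gives a relaxation instance of range $M$. It keeps the edges whose endpoints have labels in the same window, with costs $\omega$, and it measures each label from the left end of its window. We solve both instances and add the left ends back. The new label of $v$ is the least of the two results and the old label. It lies between $\bar\lambda(v)$ and $\bar\lambda(v)+M/\kappa=\bar\lambda(v)+\Delta/K$. So the new labels are $(\alpha+1,\Delta/K)$-smooth and at least $Kd'$.

\medskip\noindent{\em End of a phase.}
After $s+1$ passes the labels are $(\alpha,1/K)$-smooth, where $\alpha=K+s+1\le2K$. They are integers, so $\lambda(v)\le\lambda(y)+\alpha w'(y,v)$ on every edge. It follows that $\lceil\lambda(v)/\alpha\rceil\le\lceil\lambda(y)/\alpha\rceil+w'(y,v)$. We may therefore add $\lceil\lambda/\alpha\rceil$ to $\psi$, and the reduced weights stay nonnegative.

Since $\lambda\ge Kd'$, the new reduced distances are at most $(1-K/\alpha)d'\le(s+1)d'/K$. After $O(1)$ phases they are below 1, so they are zero and $\psi(v)=\delta(x,v)$. Besides solving the instances, the nodes only send $\psi$ and $\lambda$ to their neighbors once per pass.

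\medskip\noindent{\em Optimal paths.}
Suppose that a path $P$ from $y$ to $v$ beats the label of $v$ in one of the instances. Its endpoints are in the same window, so
\[
K\big(\delta(x,y)+w(P)-\psi(v)\big)=K\big(d'(y)+w'(P)\big)\le\lambda(y)+\omega(P)<\lambda(v)\le K\big(B(v)-\psi(v)\big).
\]
Hence every node $z$ on $P$ has $\delta(x,z)+\delta(z,v)\le\delta(x,y)+w(P)<B(v)$.
\end{proof}

\begin{lemma}\label{lem:extension}
W.h.p., Step 5 computes all distances from $D_J$ in $O(n)$ rounds.
\end{lemma}

\begin{proof}
For each source $x$, apply Lemma~\ref{lem:reduce} with $B(v)=D_J(x,v)$. By (\ref{eq:D}) and (R4), fewer than $h$ nodes $z$ satisfy $\delta(x,z)+\delta(z,v)<B(v)$. So in every instance, each $\lambda^*(v)$ is attained by a simple path with fewer than $h$ edges.

Lemma~\ref{lem:wave} with $H=h$ and $\kappa'=\kappa$ therefore solves the instance. It uses one message per node and
\[
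O(h\kappa)=O(n^{1-1/40+1/100}\log n)=O(n/\log n)
\]
logical rounds. By Corollary~\ref{cor:schedule}(a), one instance for each of the $n$ sources can be solved in $O(n)$ rounds. We do this $O(1)$ times, and the exchanges in between also take $O(n)$ rounds.
\end{proof}

\section{Conclusion}

We have shown that the randomized round complexity of exact weighted APSP in the \congest{} model is $\Theta(n)$, for directed and undirected graphs with polynomially bounded integer weights. The main step is to refine the estimates of all levels together, so that a node pays only once, up to a constant factor, for each bit of a distance.

Two questions remain. The first is whether $O(n)$ rounds can be achieved deterministically. We use randomness to choose the blocker sets, to separate nearly equal offers, and to schedule the protocols. The second is whether the bound holds for arbitrary real weights when a message can hold a constant number of distance values, as in~\cite{AR20,BN19}.

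\appendix
\section{Appendix}

\subsection{Broadcast Primitives}

We use the following standard facts without further mention.

\begin{lemma}[see~\cite{Pel00}]
Any $m$ words, each initially known to some node, can be delivered to all nodes in $O(n+m)$ rounds. Any $m$ words held in a rooted tree of depth $d$ can be delivered to its root in $O(d+m)$ rounds.
\end{lemma}

\subsection{Scheduling with Constant Overhead}

A protocol runs in logical rounds. In each of them, every node sends a string of bits, possibly empty, to all its neighbors. The length of the string includes whatever the receivers need in order to parse it and to attribute it to its protocol.

\begin{lemma}\label{lem:schedule}
Let $1\le L\le\lceil\log^2n\rceil$. Consider at most $n$ protocols with independent random choices, each lasting $O(n/L)$ logical rounds. Let $X_i(v,t)$ be the number of bits that $v$ sends in logical round $t$ of protocol $i$. Suppose that for some constant $C$ and every node $v$,
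\[
\sum_{i}\sum_t\Ex\big[2^{X_i(v,t)/(CL)}-1\big]=O(n\log n/L).
\]
Then w.h.p.\ all the protocols can be executed in $O(n)$ rounds. It suffices that the hypothesis holds for variables that are determined by the respective protocols and w.h.p.\ all agree with the $X_i(v,t)$. If the receivers can tell from a message in which logical round it was sent, then $O(\log\log n)$ further bits identify its protocol.
\end{lemma}

\begin{proof}
The leader draws independent uniform delays $d_i\in\{1,\dots,\lceil n/L\rceil\}$ and broadcasts them. Time is divided into $O(n/L)$ {\em slots}. In slot $s$, protocol $i$ executes its logical round $s-d_i$, if it has one. Fix $v$ and $s$, and let $S=\sum_iX_i(v,s-d_i)$. By independence,
\[
\Ex\big[2^{S/(CL)}\big]\ \le\ \prod_i\Big(1+\frac Ln\sum_t\Ex\big[2^{X_i(v,t)/(CL)}-1\big]\Big)\ \le\ e^{O(\log n)}.
\]
By Markov's inequality and a union bound, w.h.p.\ $S=O(L\log n)$ for all $v$ and $s$. So $O(L)$ rounds per slot suffice. The same calculation applies to variables that agree with the $X_i(v,t)$ w.h.p.

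For the last claim, the slot and the logical round determine the delay. W.h.p.\ only $O(L\log n)$ protocols share any one delay. So the rank of the protocol among them fits in a field of $O(\log\log n)$ bits.
\end{proof}

\begin{corollary}\label{cor:schedule}
Consider deterministic protocols in each of which every node sends $O(1)$ words in total. W.h.p.\ they can be executed together in $O(n)$ rounds in each of these cases:
\begin{itemize}
\item[(a)] there are at most $n$ protocols, each lasting $O(n/\log n)$ logical rounds;
\item[(b)] there are at most $\sqrt n$ protocols, each lasting $O(n)$ logical rounds.
\end{itemize}
\end{corollary}

\begin{proof}
Each message carries the number of its protocol. For (a), take $L=\lceil\log n\rceil$. Each of the $O(n)$ nonzero terms in Lemma~\ref{lem:schedule} is then $O(1)$. For (b), take $L=1$. For a large enough $C$, each of the $O(\sqrt n)$ nonzero terms is at most $\sqrt n$.
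\end{proof}

\subsection{Distances from $n^{1/3}$ Sources}

The following lemma uses Lemmas~\ref{lem:wave} and~\ref{lem:reduce}, neither of which depends on the relay system. It solves the relaxation instances on a sampled skeleton, as in~\cite{UY91,Nan14}.

\begin{lemma}\label{lem:multi}
For any set of at most $n^{1/3}$ sources, known to all nodes, w.h.p.\ every node can learn its distance from each of these sources in $O(n)$ rounds.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:reduce} to each source with $B\equiv U$. It suffices to solve one relaxation instance per source in $O(n)$ rounds. Let $M$ be the range of these instances.

The leader broadcasts a fresh set $S$ of $\lceil n^{1/4}\rceil$ uniform samples. Let $H=\lceil Cn^{3/4}\ln n\rceil$ for a large constant $C$. For each instance and each node $v$, fix a simple path that attains $\lambda^*(v)$. W.h.p., every $H-1$ consecutive nodes of each such path include a node of $S$. So $S$ cuts these paths into pieces with fewer than $H$ edges.

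For each instance we run Lemma~\ref{lem:wave} with $\kappa'=3\kappa$ in two ways.
\begin{itemize}
\item We run it once on the given labels, and obtain values $\hat\lambda(v)$.
\item For each $z\in S$ and each range $M'=1,2,4,\dots,2^{\lceil\log M\rceil}$, we run it with label 0 at $z$ and label $\infty$ elsewhere. Let $\hat\omega(z,v)$ be the least result at $v$ over all $M'$.
\end{itemize}
The value $\hat\omega(z,v)$ is at least the cost of a cheapest path from $z$ to $v$. For any path $P$ from $z$ to $v$ with fewer than $H$ edges and $\omega(P)\le M$, we have $\hat\omega(z,v)\le(1+\frac2{3\kappa})\,\omega(P)$. If $\omega(P)\ge1$, this follows by choosing $\omega(P)\le M'<2\omega(P)$. If $\omega(P)=0$, it follows from $M'=1$ and integrality.

The values $\hat\lambda(z)$ and $\hat\omega(z,z')$ for $z,z'\in S$ are then broadcast. Node $v$ outputs the least of $\hat\lambda(v)$ and all sums
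\[
\hat\lambda(z_1)+\hat\omega(z_1,z_2)+\dots+\hat\omega(z_m,v),\qquad z_1,\dots,z_m\in S .
\]
The output is at least $\lambda^*(v)$. Along the fixed optimal path, the first piece has error at most $M/(3\kappa)$, and the other pieces together have error at most $2M/(3\kappa)$. So the outputs form a solution.

There are $O(n^{1/3+1/4}\log n)\le n$ runs of Lemma~\ref{lem:wave}, each lasting $O(H\kappa)=O(n/\log n)$ logical rounds. They take $O(n)$ rounds by Corollary~\ref{cor:schedule}(a). The broadcast has $O(n^{1/3+1/2})$ words, so it also takes $O(n)$ rounds.
\end{proof}

\end{document}
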